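\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Hyp{{\mathbb H}}
\newcommand\cN{{\mathcal N}}
\newcommand\cK{{\mathcal K}}
\newcommand\cF{{\mathcal F}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tr}{Tr}

\title{$L^2$ eigenfunctions near constant negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
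We prove that the Laplacian on the universal covering of a closed manifold of dimension three or four has no $L^2$ eigenfunctions, at any energy, if the metric is $C^1$ close to a hyperbolic one. The size of the neighbourhood depends only on the dimension. Small electric and magnetic potentials are allowed, and so are stationary random coefficients. The proof twists the operator by the spin representation, which makes it invertible, and then deforms this representation to unitary ones while following a Fuglede--Kadison determinant. In higher dimension we obtain the same conclusion below any prescribed energy. For this we deduce, from a theorem of Bunina, Miasnikov and Muliarchyk, that $L^2$ kernels of elliptic operators have integer von Neumann dimension when the deck group is torsion-free and hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}

A cornerstone of the spectral theory of periodic media is the theorem of Thomas \cite{Th}: if $V$ is a bounded periodic potential on $\R^n$, then
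\[
\ker(-\Delta+V-E)\cap L^2(\R^n)=0
\]
for all $E\in\R$. Its proof continues the quasi-momentum to complex values, and so relies on the group of periods being abelian. Here we prove a statement of the same kind on hyperbolic space, with a family of spinor representations in place of the characters.

Let $(M,g)$ be a closed Riemannian manifold, and let $\Delta_g=\Div\nabla$ act on functions on its universal covering $\widetilde M$. Without further assumptions, periodic operators on coverings can have eigenvalues \cite{KOS}. The following question is usually attributed to Schoen and to Sunada; see \cite{Su,KOS,DG} for its background.

\begin{problem}\label{problem main}
If $g$ has negative sectional curvature, is the point spectrum of $-\Delta_g$ on $L^2(\widetilde M)$ empty?
\end{problem}

For locally symmetric metrics the answer is yes, by the Plancherel formula. Rellich type identities exclude eigenvalues under assumptions on the geometry at infinity \cite{DG,Ku}. Typically the curvature must converge, which does not happen for a periodic metric of variable curvature. Such assumptions cannot simply be dropped, since there are metrics with embedded eigenvalues whose curvature tends to $-1$ at the rate $1/r$ \cite{Ku}. Periodicity must therefore enter the argument even for small perturbations of the hyperbolic metric. We know of no published result that answers Problem \ref{problem main} for an open set of metrics in dimension at least three.

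We do not solve Problem \ref{problem main} in full. We solve it, in dimensions three and four, in a uniform neighbourhood of the hyperbolic metrics.

\begin{theorem}[See Theorem \ref{theorem stationary} and Corollary \ref{corollary periodic}]\label{theorem intro main}
For $n=3,4$ there is $\varepsilon_n>0$ with the following property. Let $(M,g_0)$ be a complete hyperbolic $n$-manifold of finite volume. Let $g$ be a metric, $A$ a real $1$-form and $V$ a real function on $M$ such that
\[
\|g-g_0\|_{C^1}+\|A\|_{C^1}+\|V\|_{L^\infty}\le\varepsilon_n,
\]
the norms being taken with respect to $g_0$. Then the lift of $(d+iA)^{*_g}(d+iA)+V$ to $\widetilde M$ has no $L^2$ eigenfunctions.
\end{theorem}

The same proof applies to stationary random operators. It shows that their density of states is log-H\"older continuous, as in the Euclidean theorems of Craig--Simon \cite{CS} and Bourgain--Klein \cite{BK}.

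The proof has three steps. Write $L$ for the operator and fix a real energy $E$.

First, we let $L$ act componentwise on functions with values in a Clifford module of $\R^{n,1}$. We measure them with a Hermitian form $h_x$ which is linear in $x\in\Hyp^n\subseteq\R^{n,1}$. This amounts to twisting $L$ by the non-unitary spin representation. Since $\nabla^2h=hg_0$, the identity of Rellich and Morawetz \cite{Mo} with the matrix weight $h$ bounds the twisted operator $L-E$ from below. The bound is uniform as $E\to+\infty$ (Proposition \ref{proposition weighted estimate}).

Second, we replace $L-E$ by a finite matrix $B$ with exponentially decaying coefficients and the same kernel (Lemma \ref{lemma resolvent}). After translating $L$ by a random isometry, the relevant group is a right-angled reflection group, whatever $M$ is.

Third, we deform the Gram matrix of the reflection group, in the classical manner of Tits and Vinberg \cite{Vi}, and pass to Clifford algebras. This joins the spin representation holomorphically to an arc of unitary representations (Proposition \ref{proposition deformation}). Along this family the logarithm of the determinant of the twisted matrix is subharmonic. It is finite at the spin representation. If $E$ were an eigenvalue it would be $-\infty$ on the whole arc, which is impossible (Theorem \ref{theorem determinant}).

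The use of subharmonicity goes back to \cite{CS,Br}. Twisting $L^2$ invariants by non-unitary representations was studied by L\"uck \cite{Lu2}. Boschheidgen and Jaikin-Zapirain \cite{BJ} proved that it preserves the normalised rank of finitely supported matrices over sofic groups. Our matrix $B$ has infinite support, so their theorem does not apply to it.

The restriction $n\le4$ is needed only in order to have a compact right-angled polytope. In arbitrary dimension we get a weaker result from the following integrality statement. It is the analogue for elliptic operators of Atiyah's question on $L^2$ Betti numbers \cite{At}.

\begin{theorem}[See Theorem \ref{theorem integrality}]\label{theorem intro integrality}
Let $\widetilde M\to M$ be a normal $\Gamma$-covering of a closed manifold, where $\Gamma$ is a torsion-free subgroup of a word hyperbolic group. Then $\dim_\Gamma\ker\widetilde D$ is an integer for every elliptic differential operator $D$ on $M$, and it is upper semicontinuous in $D$.
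\end{theorem}

The main ingredient here is the recent theorem of Bunina, Miasnikov and Muliarchyk \cite{BMM} on matrices over hyperbolic groups. Our part is only the reduction to such a matrix. It follows that the metrics with no eigenvalue below a given energy form a $C^1$ open set, which contains the hyperbolic metrics in every dimension (Corollary \ref{corollary all dimensions}).

Section \ref{section preliminaries} fixes the notation for covariant operators and constructs the weight $h$. Section \ref{section determinants} contains the two facts from operator theory that we need. Theorems \ref{theorem intro main} and \ref{theorem intro integrality} are proved in Section \ref{section main}, and Section \ref{section open} records what is left open.

\section{Preliminaries on von Neumann dimension and hyperbolic space}\label{section preliminaries}

\subsection{Covariant operators}

Let a countable group $\Lambda$ act on a standard probability space $(\Omega,\mathbb P)$, preserving the measure, and let $\cK$ be a separable Hilbert space. We write $\cN(\cK)$ for the algebra of essentially bounded measurable families $T=(T_\omega)$ of operators on $\ell^2(\Lambda;\cK)$ whose blocks satisfy
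\[
T_{g\omega}(gv,gw)=T_\omega(v,w)\qquad(g,v,w\in\Lambda).
\]
It is a von Neumann algebra with the faithful normal trace
\[
\tau(T)=\int_\Omega\Tr T_\omega(1,1)\,d\mathbb P(\omega),
\]
which is finite when $\dim\cK<\infty$. If $\Omega$ is a point, the trace of a projection is the von Neumann dimension $\dim_\Lambda$ of its image \cite{At,Lu1}.

We use two standard consequences of the polar decomposition. If $p,q$ are projections and some $T\in\cN(\cK)$ maps $\im p$ injectively into $\im q$, then $\tau(p)\le\tau(q)$. If $\dim\cK<\infty$, an element of $\cN(\cK)$ which is bounded below is invertible.

The spectral density function and the Fuglede--Kadison determinant \cite{FK} of $B\in\cN(\C^k)$ are given by
\[
F_B(\delta):=\tau\big(1_{[0,\delta]}(|B|)\big),\qquad \log\det B:=\tau(\log|B|)\in[-\infty,+\infty).
\]
The determinant is multiplicative. It is positive if $B$ is invertible, and zero if $B$ has a kernel.

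\subsection{Right-angled polytopes}\label{subsection polytopes}

Let $\R^{n,1}$ carry the form $(x,y)=-x_0y_0+x_1y_1+\dots+x_ny_n$, with standard basis $e_0,\dots,e_n$. Let $\Hyp^n=\{(x,x)=-1,\ x_0>0\}$, with metric $g_0$ and base point $o=e_0$. Unless stated otherwise, $\nabla$, $\Div$ and $\Delta$ refer to $g_0$. The bottom of the spectrum of $-\Delta$ is $\lambda_0:=(n-1)^2/4$.

Compact polytopes $P\subseteq\Hyp^n$ with all dihedral angles equal to $\pi/2$ exist for $n=2,3,4$: the right-angled pentagon, dodecahedron and $120$-cell. They do not exist for $n\ge5$ \cite{Vi,PV}. Fix such a $P$. Its outer unit normals $\nu_1,\dots,\nu_N$ span $\R^{n,1}$. The reflections $r_i(x)=x-2(x,\nu_i)\nu_i$ generate a discrete group $\Lambda$ with fundamental domain $P$. Its defining relations are
\begin{equation}\label{equation relations}
r_i^2=1,\qquad r_ir_j=r_jr_i\quad\text{if the facets $i\ne j$ are adjacent,}
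\end{equation}
and $(\nu_i,\nu_j)=0$ for adjacent facets. We denote the word length by $|w|$. There is $\kappa>0$ such that $d(P,wP)\ge\kappa|w|-\kappa^{-1}$ for all $w\in\Lambda$.

\subsection{A matrix weight}\label{subsection weight}

Let $S$ be a finite-dimensional complex Clifford module. That is, we are given a linear map $\gamma:\R^{n,1}\to\operatorname{End}S$ with $\gamma(x)^2=(x,x)$. Choose an inner product on $S$ which is invariant under the finite group generated by the $\gamma_j:=\gamma(e_j)$. Then $\gamma_0$ is skew-Hermitian and $\gamma_1,\dots,\gamma_n$ are Hermitian, so $\gamma(x)^*=\gamma_0\gamma(x)\gamma_0$. Put
\[
h_x:=-\gamma_0\gamma(x).
\]

\begin{lemma}\label{lemma weight}
For $x\in\Hyp^n$ the operator $h_x$ is Hermitian and $e^{-d(o,x)}\le h_x\le e^{d(o,x)}$. Moreover,
\begin{equation}\label{equation weight}
\nabla^2h=h\,g_0,\qquad -|\xi|\,h_x\le\nabla_\xi h\le|\xi|\,h_x\quad(\xi\in T_x\Hyp^n).
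\end{equation}
If $\nu$ is a unit spacelike vector and $r$ is the corresponding reflection, then
\begin{equation}\label{equation equivariance}
\gamma(\nu)^*h_x\gamma(\nu)=h_{rx}.
\end{equation}
\end{lemma}
\begin{proof}
For $x=x_0e_0+x'\in\R^{n,1}$ we have $h_x=x_0-\gamma_0\gamma(x')$. The operator $\gamma_0\gamma(x')$ is Hermitian with square $|x'|^2$. Hence the eigenvalues of $h_x$ lie in $\{x_0\pm|x'|\}$, and on $\Hyp^n$ these numbers are $e^{\pm d(o,x)}$.

The Hessian formula holds for the restriction of any linear function to $\Hyp^n$. If $|\xi|=1$, then $x\pm\xi$ are future null vectors, so $h_x\pm\nabla_\xi h=h_{x\pm\xi}\ge0$.

Finally, $\gamma(\nu)\gamma(x)\gamma(\nu)=-\gamma(rx)$ and $\gamma_0^2=-1$. Therefore the left hand side of \eqref{equation equivariance} is $\gamma_0\gamma(\nu)\gamma(x)\gamma(\nu)=h_{rx}$.
\end{proof}

For $u:\Hyp^n\to S$ we set
\[
\|u\|_h^2:=\int_{\Hyp^n}\la hu,u\ra,\qquad\|\nabla u\|_h^2:=\int_{\Hyp^n}\sum_j\la h\nabla_ju,\nabla_ju\ra,
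\]
where $j$ runs over an orthonormal frame. By \eqref{equation weight} we have $h_y\le e^{d(x,y)}h_x$.

\section{Projectors and twisted determinants}\label{section determinants}

The first lemma compares dimensions by means of an injective spectral projector. Bei and Piovani use this device in \cite[Section 3]{BP}.

\begin{lemma}\label{lemma projector}
Let $\C^k\subseteq\cK$, and let $\Pi$ be the orthogonal projection of $\ell^2(\Lambda;\cK)$ onto $\ell^2(\Lambda;\C^k)$. Let $B\in\cN(\C^k)$ and let $p\in\cN(\cK)$ be a projection. If $\Pi$ is injective on $\im p$ and $\|B\Pi u\|\le\delta\|\Pi u\|$ for all $u\in\im p$, then $\tau(p)\le F_B(\delta)$.
\end{lemma}
\begin{proof}
Put $q=1_{[0,\delta]}(|B|)$. Every non-zero $v\in\ell^2(\Lambda;\C^k)$ with $qv=0$ satisfies $\|Bv\|>\delta\|v\|$. Hence $q\Pi$ maps $\im p$ injectively into $\im q$.
\end{proof}

Given $B\in\cN(\C^k)$, put $\beta(g):=\operatorname{ess\,sup}_\omega\|B_\omega(1,g)\|$. Let $\rho:\Lambda\to GL_d(\C)$ be a representation with $\sum_g\beta(g)\|\rho(g)\|<\infty$. The \emph{twist} $B^\rho\in\cN(\C^k\otimes\C^d)$ is defined by
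\[
B^\rho_\omega(v,w):=B_\omega(v,w)\otimes\rho(v^{-1}w).
\]
It is bounded, because its part supported on $\{v^{-1}w=g\}$ has norm at most $\beta(g)\|\rho(g)\|$. If we set $(\Theta_\rho\xi)(w):=\rho(w)\xi(w)$, then for finitely supported $\xi$
\begin{equation}\label{equation conjugation}
\Theta_\rho B^\rho_\omega\,\xi=(B_\omega\otimes1)\Theta_\rho\,\xi.
\end{equation}

\begin{theorem}\label{theorem determinant}
Let $U\subseteq\C$ be an open disc. Let $\rho_z:\Lambda\to GL_d(\C)$ be representations depending holomorphically on $z\in U$, such that
\begin{equation}\label{equation summability}
\sum_{g\in\Lambda}\beta(g)\sup_{z\in U}\|\rho_z(g)\|<\infty.
\end{equation}
Assume that $\rho_z$ is conjugate to a unitary representation for all $z$ in a non-degenerate segment $I\subseteq U$. Assume also that $B^{\rho_z}$ is invertible for some $z\in U$. Then $\det B>0$. In particular $F_B(0)=0$, and there is $C>0$ such that
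\[
F_B(\delta)\le\frac{C}{\log(1/\delta)}\qquad(0<\delta<1).
\]
\end{theorem}
\begin{proof}
By \eqref{equation summability}, $T(z):=B^{\rho_z}$ is holomorphic in operator norm. For $\eta>0$, cyclicity of the trace gives
\[
\partial_z\partial_{\bar z}\,\tau\big(\log(T^*T+\eta)\big)=\eta\,\tau\big((T^*T+\eta)^{-1}(T')^*(TT^*+\eta)^{-1}T'\big)\ge0.
\]
These subharmonic functions decrease to $2\log\det T(z)$ as $\eta\to0$. The limit is finite at one point, so it is subharmonic and not identically $-\infty$ (cf.\ \cite{Br}). A segment is not a polar set \cite[Chapter 3]{Ra}. Therefore $\det T(z)>0$ for some $z\in I$.

For this $z$ we may assume that $\rho:=\rho_z$ is unitary, since conjugation does not change the determinant. Then $\Theta_\rho$ is unitary, and it acts as the identity on vectors supported at $1\in\Lambda$. By \eqref{equation conjugation}, every bounded Borel function of $|B^\rho_\omega|$ has the same $(1,1)$ block as the corresponding function of $|B_\omega|\otimes1$. It follows that $\log\det B^\rho=d\log\det B$, and so $\det B>0$. The last assertions follow from
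\[
\log\det B\le F_B(\delta)\log\delta+k\log\max(1,\|B\|).\qedhere
\]
\end{proof}

\section{Periodic operators on hyperbolic space}\label{section main}

We consider scalar operators on $\Hyp^n$ of the form
\begin{equation}\label{equation operator}
Lu=-\Div\big((1+a)\nabla u\big)+b\cdot\nabla u+Vu.
\end{equation}
Here $a$ is a Lipschitz field of real symmetric endomorphisms, while the vector field $b$ and the function $V$ are bounded, measurable and possibly complex. We put
\[
|L|:=\operatorname{ess\,sup}\big(|a|+|\nabla a|+|b|+|V|\big)
\]
and always assume that $|L|\le1/4$. Weak solutions of $Lu=f$ with $f\in L^2_{loc}$ belong to $H^2_{loc}$. On vector-valued functions $L$ acts componentwise.

\subsection{A weighted estimate}

The following estimate holds in every dimension and does not use periodicity.

\begin{proposition}\label{proposition weighted estimate}
There are $\varepsilon,C>0$, depending only on $n$, with the following property. If $|L|\le\varepsilon$ and $E\ge\lambda_0-\frac18$, then
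\[
\|u\|_h\le C\|(L-E)u\|_h
\]
for every $u\in H^2_{loc}(\Hyp^n;S)$ with $\|u\|_h<\infty$.
\end{proposition}
\begin{proof}
Put $f=(L-E)u$. We may assume that $\|f\|_h<\infty$. Apply the Caccioppoli inequality to the components of $h_x^{1/2}u$ on the unit ball about $x$, and integrate in $x$. This gives $\|\nabla u\|_h<\infty$. Let $\chi_r$ be cut-off functions equal to $1$ on $B(o,r)$, with uniformly bounded first and second derivatives. Then $\|[L,\chi_r]u\|_h\to0$. After mollifying, it is therefore enough to treat $u\in C^\infty_c$.

Let $\la\cdot,\cdot\ra_2$ be the unweighted $L^2$ product, and put
\[
X=\|\nabla u\|_h^2,\quad Y=\|u\|_h^2,\quad Z^2=X+Y,\quad Ku=\sum_l(\nabla_lh)\nabla_lu+\frac n2hu.
\]
Since $h$ is Hermitian and $\Delta h=nh$, integration by parts gives
\begin{equation}\label{equation energy}
\Real\la u,Ku\ra_2=0,\qquad\Real\la-\Delta u,hu\ra_2=X-\frac n2Y.
\end{equation}
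Let $c$ be any Lipschitz field of real symmetric endomorphisms. Integrate by parts twice, using the symmetry of $\nabla^2u$ and $\nabla^2h=hg_0$. With summation over repeated indices, we obtain
\begin{multline}\label{equation rellich}
\Real\big\la-\Div(c\nabla u),(\nabla_lh)\nabla_lu\big\ra_2\\
=\int c_{jk}\la\nabla_ju,h\nabla_ku\ra-\frac12\int\big\la\nabla_ju,\nabla_l(c_{jk}\nabla_lh)\nabla_ku\big\ra.
\end{multline}
For $c=1$ the right hand side is $X-\frac n2X$. Together with \eqref{equation energy} this yields
\begin{align}
\Real\la(-\Delta-E)u,Ku\ra_2&=X-\frac{n^2}4Y,\label{equation first}\\
\Real\la(-\Delta-E)u,Ku-hu\ra_2&=\Big(E-\frac{n(n-2)}4\Big)Y.\label{equation second}
\end{align}

We now bound the left hand sides. Write $(-\Delta-E)u=f-(L+\Delta)u$. By \eqref{equation weight},
\[
|\la(\nabla_\xi h)v,v'\ra|\le|\xi|\,\la hv,v\ra^{1/2}\la hv',v'\ra^{1/2}.
\]
Hence $f$ contributes at most $C\|f\|_hZ$, and the terms with $b$ and $V$ contribute at most $C|L|Z^2$. The term with $a$ also contributes at most $C|L|Z^2$. For its pairing with $(\nabla_lh)\nabla_lu$ this follows from \eqref{equation rellich} with $c=a$. For its pairing with $hu$ it follows from one integration by parts. None of these constants depends on $E$.

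Since $\lambda_0=\frac{n(n-2)}4+\frac14$, the coefficient of $Y$ in \eqref{equation second} is at least $\frac18$. Thus \eqref{equation second} bounds $Y$, and then \eqref{equation first} bounds $X$:
\[
Z^2\le C'\big(|L|Z^2+\|f\|_hZ\big),
\]
where $C'$ depends only on $n$. If $C'|L|\le\frac12$, then $Z\le2C'\|f\|_h$.
\end{proof}

\subsection{Deformation of the spin representation}

In this subsection and the next, $2\le n\le4$, and $P$, $\Lambda$ are as in Subsection \ref{subsection polytopes}. Let $\cF=\bigwedge^\bullet\C^N$ with its standard inner product. Let $\epsilon_i$ be exterior multiplication by the $i$-th basis vector and let $\iota_i=\epsilon_i^*$. For $z\in\C$ define
\[
Q_{ij}(z):=(1-z)\delta_{ij}+z(\nu_i,\nu_j),\qquad c_i(z):=\epsilon_i+\sum_jQ_{ij}(z)\iota_j.
\]
The canonical anticommutation relations give
\begin{equation}\label{equation clifford}
c_i(z)c_j(z)+c_j(z)c_i(z)=2Q_{ij}(z).
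\end{equation}
Note that $c_i(0)$ is a Hermitian involution.

\begin{proposition}\label{proposition deformation}
The formula $\rho_z(r_i):=c_i(z)\otimes c_i(0)$ defines representations of $\Lambda$ on $\cF\otimes\cF$, polynomial in $z$, with the following properties.
\begin{enumerate}
\item For real $z$ close to $0$, $\rho_z$ is conjugate to a unitary representation.
\item The representation $\rho_1$ has a finite invariant filtration such that each successive quotient $(\sigma,S)$ is a Clifford module of $\R^{n,1}$ whose weight satisfies
\begin{equation}\label{equation sigma}
\sigma(w)^*h_x\sigma(w)=h_{w^{-1}x}\qquad(w\in\Lambda,\ x\in\Hyp^n).
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
We have $Q_{ii}(z)=1$, and $Q_{ij}(z)=0$ for adjacent facets. By \eqref{equation clifford}, each $\rho_z(r_i)$ is an involution. For adjacent facets both tensor factors anticommute, so $\rho_z(r_i)$ and $\rho_z(r_j)$ commute. Thus the relations \eqref{equation relations} hold.

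For real $z$ close to $0$ the matrix $Q(z)$ is positive definite. The $c_i(z)$ then lie in the image of its Pin group, which is compact. Hence $\rho_z(\Lambda)$ is relatively compact, which proves (1).

For $y\in\R^N$ put $c(y)=\sum y_ic_i(1)$ and $\pi(y)=\sum y_i\nu_i$. The map $\pi:\R^N\to\R^{n,1}$ is surjective, and $c(y)^2=(\pi y,\pi y)$. If $y\in\ker\pi$, then $c(y)$ anticommutes with every $c(y')$ and has square zero. Let $\cF_j$ be the sum of the subspaces $c(y_1)\cdots c(y_j)\cF$ with $y_1,\dots,y_j\in\ker\pi$. These spaces decrease, are invariant under all $c(y)$, and vanish for $j>\dim\ker\pi$.

On $\cF_j/\cF_{j+1}$ the operator $c(y)$ depends only on $\pi(y)$. It therefore defines a Clifford action $\gamma'$ of $\R^{n,1}$. On $S=(\cF_j/\cF_{j+1})\otimes\cF$ put $\gamma=\gamma'\otimes1$, and use a product inner product. Then $\sigma(r_i)=\gamma'(\nu_i)\otimes c_i(0)$. Since $c_i(0)$ is unitary, \eqref{equation equivariance} gives \eqref{equation sigma} for the generators, and hence for all $w$.
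\end{proof}

\subsection{Absence of eigenvalues}

For an isometry $w$ put $U_wu=u\circ w^{-1}$. We identify $L^2(\Hyp^n)$ with $\ell^2(\Lambda;L^2(P))$. A \emph{stationary family} consists of operators $L_\omega$ of the form \eqref{equation operator}, with coefficients measurable in $\omega\in\Omega$, such that
\[
L_{w\omega}=U_wL_\omega U_w^{-1}\qquad(w\in\Lambda).
\]

A partition of $P$ into $k$ cells induces a $\Lambda$-invariant partition of $\Hyp^n$. We write $\Pi$ for the orthogonal projection onto the functions that are constant on each cell, so that $\im\Pi\simeq\ell^2(\Lambda;\C^k)$. The next lemma is an estimate of Combes--Thomas type \cite{CT} with a prescribed rate.

\begin{lemma}\label{lemma resolvent}
Let $E\in\R$ and $t>0$. There are $\mu\ge1$ and a partition of $P$ with the following property. For every $L$ with $|L|\le\frac14$, the operator $L-E+\mu\Pi$ has an inverse $R:L^2\to H^1$, and
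\[
\|e^{\varphi}Re^{-\varphi}\|_{L^2\to L^2}\le1
\]
for every bounded real $t$-Lipschitz function $\varphi$.
\end{lemma}
\begin{proof}
Let $q$ be the sesquilinear form of $L-E$ on $H^1$. There is $c=c(t,E)\ge0$ such that
\[
\Real q(e^{-\varphi}u,e^{\varphi}u)\ge\tfrac12\|\nabla u\|^2-c\|u\|^2.
\]
Put $\mu=c+2$. In the Klein model, cut $P$ by a cubical grid into convex cells of hyperbolic diameter at most $r$. On $P$ the hyperbolic and Euclidean metrics are comparable. The Poincar\'e inequality for convex sets \cite{PW} therefore gives
\[
\|(1-\Pi)u\|\le C_0r\|\nabla u\|,
\]
with $C_0$ independent of $r$. Comparing integral kernels on each cell, we also have $\|e^\varphi\Pi e^{-\varphi}-\Pi\|\le e^{tr}-1$.

Choose $r$ so that $\mu C_0^2r^2\le\frac14$ and $\mu(e^{tr}-1)\le1$. Then
\[
\Real\big(q(e^{-\varphi}u,e^{\varphi}u)+\mu\la e^\varphi\Pi e^{-\varphi}u,u\ra_2\big)\ge\tfrac14\|\nabla u\|^2+\|u\|^2,
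\]
and the Lax--Milgram theorem concludes the proof.
\end{proof}

\begin{theorem}\label{theorem stationary}
Let $2\le n\le4$. There is $\varepsilon>0$, depending only on $n$, such that the following holds for every stationary family with $|L_\omega|\le\varepsilon$ and every $E\in\R$.
\begin{enumerate}
\item For almost every $\omega$, the equation $L_\omega u=Eu$ has no non-zero solution in $L^2(\Hyp^n)$.
\item If the $L_\omega$ are self-adjoint, there is $C>0$ such that, for all small $\delta>0$,
\[
\tau\big(1_{[E-\delta,E+\delta]}(L)\big)\le\frac C{\log(1/\delta)}.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Every $L^2$ solution lies in $H^1$, by the Caccioppoli inequality. For $u\in H^1$ we have $\|\nabla u\|^2\ge\lambda_0\|u\|^2$. Hence, if $\varepsilon$ is small,
\[
\Real\la L_\omega u,u\ra_2\ge\big(\lambda_0-\tfrac1{16}\big)\|u\|^2.
\]
This proves both claims for $E<\lambda_0-\frac18$. From now on assume that $E\ge\lambda_0-\frac18$, and that $\varepsilon$ is also as small as Proposition \ref{proposition weighted estimate} requires.

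\emph{The matrix $B$.} Let $U=\{|z|<2\}$, and let $K_0\ge1$ bound $\|\rho_z(r_i)\|$ for all $z\in U$ and all $i$. Choose $t\ge\frac12$ with $e^{\kappa t}>NK_0$. Let $\mu$, $\Pi$ and $R_\omega$ be given by Lemma \ref{lemma resolvent}, and define
\[
B_\omega:=1-\mu\Pi R_\omega\Pi\quad\text{on }\im\Pi.
\]
Since $\Pi$ commutes with $\Lambda$, we have $B\in\cN(\C^k)$. Applying the lemma with $\varphi=t\min\{d(\cdot,gP),d(P,gP)\}$ gives
\[
\beta(g)\le(1+\mu)e^{-t\,d(P,gP)}\le Ce^{-\kappa t|g|}.
\]
At most $N^\ell$ elements of $\Lambda$ have length $\ell$, so \eqref{equation summability} holds.

\emph{The twist $B^{\rho_1}$ is invertible.} With respect to the filtration of Proposition \ref{proposition deformation}, $B^{\rho_1}$ is block triangular with diagonal blocks $B^\sigma$. It is therefore enough to show that each $B^\sigma$ is bounded below.

Let $\xi\in\ell^2(\Lambda;\C^k\otimes S)$ be finitely supported. View $v=\Theta_\sigma\xi$ as a compactly supported function $\Hyp^n\to S$ which is constant on each cell. Put $u=\mu R_\omega v$. Apply Lemma \ref{lemma resolvent} with $\varphi=\min\{\frac12d(o,\cdot),s\}$ and let $s\to\infty$. This shows that $e^{d(o,\cdot)/2}u\in L^2$, and so $\|u\|_h<\infty$ by Lemma \ref{lemma weight}. By construction,
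\[
B_\omega v=v-\Pi u,\qquad(L_\omega-E)u=\mu B_\omega v.
\]
The form $h$ varies by a bounded factor on each cell, so $\|\Pi u\|_h\le C\|u\|_h$. Proposition \ref{proposition weighted estimate} now gives
\[
\|v\|_h\le\|B_\omega v\|_h+C\|u\|_h\le C'\|B_\omega v\|_h,
\]
with $C'$ independent of $\omega$ and $\xi$.

By \eqref{equation sigma} and the compactness of $P$, the norms $\|\Theta_\sigma\eta\|_h$ and $\|\eta\|$ are equivalent on $\ell^2(\Lambda;\C^k\otimes S)$. In view of \eqref{equation conjugation}, the last inequality reads $\|\xi\|\le C''\|B^\sigma_\omega\xi\|$. Finitely supported vectors are dense, so $B^\sigma$ is bounded below.

\emph{Conclusion.} All the hypotheses of Theorem \ref{theorem determinant} are now verified, so $\det B>0$. If $u\in H^1$ and $f=(L_\omega-E)u\in L^2$, then
\begin{equation}\label{equation birman}
u=R_\omega f+\mu R_\omega\Pi u,\qquad B_\omega\Pi u=\Pi R_\omega f.
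\end{equation}
Taking $f=0$, we see that $\Pi$ injects $\ker(L_\omega-E)$ into $\ker B_\omega$. The latter vanishes almost surely, because $F_B(0)=0$. This proves (1).

For (2), let $\delta\le\frac12$ and $p=1_{[E-\delta,E+\delta]}(L)$. For $u\in\im p$ we have $\|f\|\le\delta\|u\|$. Since $\|R_\omega\|\le1$, \eqref{equation birman} gives
\[
\|u\|\le2\mu\|\Pi u\|,\qquad\|B_\omega\Pi u\|\le2\mu\delta\|\Pi u\|.
\]
By Lemma \ref{lemma projector}, $\tau(p)\le F_B(2\mu\delta)$, and Theorem \ref{theorem determinant} gives the required bound.
\end{proof}

\begin{corollary}\label{corollary periodic}
Let $2\le n\le4$, and let $\Gamma$ be a lattice in $G=\operatorname{Isom}(\Hyp^n)$. Let $L$ be a $\Gamma$-invariant operator of the form \eqref{equation operator} with $|L|\le\varepsilon$. Then $L$ has no real eigenvalue on $L^2(\Hyp^n)$. In particular, Theorem \ref{theorem intro main} holds.
\end{corollary}
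\begin{proof}
Take $\Omega=G/\Gamma$ with its invariant probability measure, and put $L_{g\Gamma}=U_gLU_g^{-1}$. This is a stationary family for the action of $\Lambda\subseteq G$. All its members are unitarily equivalent to $L$, so the first claim follows from Theorem \ref{theorem stationary}.

In the situation of Theorem \ref{theorem intro main}, let $\theta$ be the ratio of the volume forms of $g$ and $g_0$, and put $1+a=g^{-1}g_0$. Then
\[
-\Delta_gu=-\Div\big((1+a)\nabla u\big)-\big((1+a)\nabla\log\theta\big)\cdot\nabla u.
\]
The potentials only add terms of order at most one, with coefficients $O(\varepsilon_n)$. So the operator has the form \eqref{equation operator} with $|L|\le C\varepsilon_n$. The $L^2$ spaces of $g$ and $g_0$ coincide, and the eigenvalues are real by self-adjointness.
\end{proof}

\subsection{Integrality, and arbitrary dimension}

We use the following case of \cite[Theorem B and Corollary B.1]{BMM}.

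\begin{theorem}[Bunina--Miasnikov--Muliarchyk]\label{theorem bmm}
Let $\Gamma$ be a torsion-free subgroup of a word hyperbolic group with word length $|\cdot|$. Let $B$ be a bounded equivariant operator on $\ell^2(\Gamma;\C^k)$ such that $\sum_ge^{2t|g|}\|B(1,g)\|^2<\infty$ for some $t>0$. Then $\dim_\Gamma\ker B\in\Z$.
\end{theorem}

\begin{theorem}\label{theorem integrality}
Let $\Gamma$ be as in Theorem \ref{theorem bmm}, and let $\widetilde M\to M$ be a connected normal $\Gamma$-covering of a closed manifold. Let $D$ be an elliptic differential operator of order $m\ge1$ between vector bundles on $M$, with lift $\widetilde D$. Then the $L^2$ kernel of $\widetilde D$ has integer $\Gamma$-dimension. Moreover,
\[
\dim_\Gamma\ker\widetilde D'\le\dim_\Gamma\ker\widetilde D
\]
for every operator $D'$ of order $m$ whose coefficients are uniformly close enough to those of $D$.
\end{theorem}
\begin{proof}
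Fix metrics on $M$ and on the bundles. Every $L^2$ solution of $\widetilde Du=0$ lies in the Sobolev space $H^m$, and on this space $\|u\|_{H^m}\le C(\|\widetilde Du\|+\|u\|)$ \cite{At,Sh}.

Choose a bounded fundamental domain $F$ and a point $o\in F$. Write the space of $L^2$ sections as $\ell^2(\Gamma;L^2(F))$. Given $\eta>0$, Rellich's theorem provides a finite-dimensional subspace $\C^k\subseteq L^2(F)$ such that the projection $\Pi$ onto $\ell^2(\Gamma;\C^k)$ satisfies $\|(1-\Pi)u\|\le\eta\|u\|_{H^m}$. For small $\eta$ the form
\[
q(u,u')=\la\widetilde Du,\widetilde Du'\ra_2+\la\Pi u,u'\ra_2
\]
is thus coercive on $H^m$. Let $R:L^2\to H^m$ be the associated inverse, and put $B=1-\Pi R\Pi$ on $\im\Pi$.

If $\widetilde Du=0$, then $u=R\Pi u$, and so $B\Pi u=0$. Conversely, let $Bv=0$ and $u=Rv$. Then $\Pi u=v$ and
\[
\|\widetilde Du\|^2+\|v\|^2=q(u,u)=\|v\|^2,
\]
so $\widetilde Du=0$. Thus $\Pi$ is an equivariant isomorphism from $\ker\widetilde D$ onto $\ker B$.

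Let $\varphi_s$ be a smoothing of $\min\{d(o,\cdot),s\}$ which differs from it by at most a constant. We choose it so that this constant, and the derivatives of $\varphi_s$ of orders $1,\dots,m$, are bounded independently of $s$. Then $q(e^{-t\varphi_s}u,e^{t\varphi_s}u')$ differs from $q(u,u')$ by $O(t)\|u\|_{H^m}\|u'\|_{H^m}$. For a fixed small $t>0$, the operators $e^{t\varphi_s}Re^{-t\varphi_s}$ are therefore bounded uniformly in $s$. Letting $s\to\infty$, we get $e^{t\,d(o,\cdot)}Rv\in L^2$ for every $v$ supported in $F$.

By the \v Svarc--Milnor lemma, $|g|\le Cd(o,go)+C$ for $g\in\Gamma$. Since $B$ is self-adjoint, it satisfies the hypothesis of Theorem \ref{theorem bmm}. This proves integrality.

If $D'$ is close to $D$, the same $\Pi$ can be used for $D'$, and the resulting $B'$ is close to $B$ in norm. Lemma \ref{lemma projector}, applied to the projection onto $\ker B'$, gives
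\[
\dim_\Gamma\ker B'\le F_B(\|B'-B\|).
\]
The right hand side is less than $\dim_\Gamma\ker B+1$ once $\|B'-B\|$ is small. As both dimensions are integers, the claim follows.
\end{proof}

\begin{corollary}\label{corollary all dimensions}
Let $M$ be a closed manifold of any dimension whose fundamental group is torsion-free and hyperbolic, and let $E_0>0$. The smooth metrics $g$ for which $-\Delta_g$ has no eigenvalue in $[0,E_0]$ on $L^2(\widetilde M)$ form a $C^1$ open set. This set contains every hyperbolic metric on $M$.
\end{corollary}
\begin{proof}
Let $g$ be such a metric and let $E\in[0,E_0]$. By Theorem \ref{theorem integrality}, $\ker(-\Delta_{g'}-E')=0$ for all $(g',E')$ near $(g,E)$. Finitely many of these neighbourhoods cover $\{g\}\times[0,E_0]$. The last assertion holds because the Laplacian of $\Hyp^n$ has no eigenvalues.
\end{proof}

Applying Theorem \ref{theorem integrality} to the Dolbeault Laplacians also gives the following. For these deck groups, it answers the part of a question in \cite[Section 5.2]{BP} that concerns Hodge numbers.

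\begin{corollary}
Let $\Gamma$ be as in Theorem \ref{theorem bmm}. The $L^2$ Hodge numbers of a normal $\Gamma$-covering of a compact complex manifold are integers. They are upper semicontinuous under deformations of the complex structure.
\end{corollary}

\section{Open problems}\label{section open}

\subsection{Dimension at least five}

Proposition \ref{proposition weighted estimate} and Theorem \ref{theorem determinant} hold without any restriction on the dimension. What is missing for $n\ge5$ is a substitute for Proposition \ref{proposition deformation}. In that range the neighbourhood given by Corollary \ref{corollary all dimensions} may shrink as $E_0$ grows.

\begin{problem}
Does Theorem \ref{theorem intro main} hold for $n\ge5$?
\end{problem}

\subsection{Metrics far from constant curvature}

The smallness of $|L|$ is used to absorb the error terms in \eqref{equation first} and \eqref{equation second}. For a general negatively curved metric we have no weight that plays the role of $h$ at all energies.

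\begin{problem}
Does Problem \ref{problem main} have a positive answer for every closed $4$-manifold whose sectional curvature is sufficiently pinched?
\end{problem}

\end{document}
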